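\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\VV}{\mathbb V}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathfrak H}
\newcommand{\Hol}{\mathcal H}
\newcommand\M[1]{{\mathcal M}_{#1}}
\newcommand\barM[1]{\overline{\mathcal M}_{#1}}
\newcommand\A[1]{{\mathcal A}_{#1}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Tr}{\mathrm{Tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Theta Series and Moduli Spaces of Curves]
{Theta Series, Teichm\"uller Modular Forms and the Middle Cohomology of Moduli Spaces of Curves of Arbitrary Genus}
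\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a nonzero holomorphic class of degree at most $3g-3$ in the cohomology of a symplectic local system on a Siegel modular variety stays nonzero on some Hecke translate of the Jacobian locus. Theta series in six variables then give automorphic classes in the middle cohomology of moduli spaces of curves with level structure, in every genus. For explicit levels independent of the genus, we determine the local systems that receive such holomorphic classes, and we obtain canonical forms. A generalization of Ichikawa's form $\chi_9$ turns theta series into Teichm\"uller cusp forms of level one. It yields a nonzero form of weight $32$ for every $g\ge3$.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Three results are proved here, each for all genera $g\ge3$.
The first is a Lefschetz theorem for the Torelli map. Up to Hecke translation, pullback from the moduli space $\A g[N]$ of abelian varieties with level structure is injective on holomorphic classes in all degrees up to $3g-3$ (Theorem~\ref{Lefschetz}).
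The second needs no Hecke translation. For explicit levels $N$, such as $N=6$, it determines the local systems whose middle cohomology on the moduli space $\M g[N]$ of curves receives a nonzero holomorphic class from $\A g[N]$ (Theorem~\ref{fixedlevel}).
The third constructs a nonzero Teichm\"uller cusp form of level one and weight $32$ (Theorem~\ref{levelone}).
It follows from the first two that $\M g[6]$ has positive geometric genus, and that Hodge structures of Siegel cusp forms of degree \emph{three} and weight $g+1$ occur in the middle cohomology in genus $g$ (Corollary~\ref{pg} and Theorem~\ref{motives}).

\bigskip
Let $\VV_\mu$ be the symplectic local system of highest weight $\mu$. Cl\'ery, Faber and van der Geer \cite{CFG} identify the last step of the Hodge filtration on $H^{3g-3}(\M g,\VV_\mu)$ with a space of Teichm\"uller modular forms. For $g=3$ they construct all these forms from concomitants of ternary quartics, and for even $\mu$ they recover the classes that Faltings and Chai \cite{FC} attach to Siegel modular forms.

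This link with automorphic forms depends on the dominance of the Torelli map. For $g\ge4$ the holomorphic class of a Siegel cusp form has degree $g(g+1)/2>3g-3$, so it vanishes on Jacobians. The classical Lefschetz theorem is not available for large $g$ either, since the Jacobian locus has codimension $(g-2)(g-3)/2$. One is left with the question which holomorphic automorphic classes survive, and whether any lie in the middle degree.

For \emph{Shimura} subvarieties, restriction to Hecke translates was studied by Oda \cite{Oda} and by Clozel and Venkataramana \cite{CV}. We use their reduction to a question about one tangent space. To answer that question for an arbitrary Hodge generic subvariety we use the Ax--Schanuel theorem of Mok, Pila and Tsimerman \cite{MPT}. That theorem has served as a source of transversality before, for example in \cite{KU,GMST}.

The classes that we use are theta series of quadratic forms in $2$, $4$ and $6$ variables. They are differential forms of degree $g$, $2g-1$ and $3g-3$. On the Siegel side such forms are known from the work of Freitag \cite{Fr} and Weissauer \cite{We}; see also Anderson \cite{An}. The third of these degrees is the dimension of $\M g$. To show that the pullbacks are nonzero at a fixed level, we expand them at a totally degenerate curve. There the leading coefficient is nonzero because a chain of tetrahedra is infinitesimally rigid (\S\ref{degenerate}).

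In degree $3g-3$, pullback amounts to contraction with one vector-valued Teichm\"uller modular form $\chi$, which for $g=3$ is $\chi_9$. In \S\ref{concomitant} we contract its powers with theta series of unimodular lattices. This gives cusp forms whose weight does not depend on $g$. By contrast, a nonzero Siegel cusp form of degree $g$ has weight at least $g/2$ (see \cite{Fr}). The partition functions of holomorphic vertex algebras \cite{CC} also have weight independent of $g$, but they are not cusp forms.

The cohomological results require a level structure. We do not obtain a canonical form on $\barM g$ itself, and Remark~\ref{necessary} explains why pullback from $\A g$ cannot give one. Nor do we address the automorphy of the motives found in \cite{CFG} for odd local systems on $\M3$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Holomorphic Classes}

Throughout, $g\ge3$. For $N\ge3$ let $\Gamma(N)\subset\Sp(2g,\ZZ)$ be the principal congruence subgroup and $\A g[N]=\Gamma(N)\backslash\HH_g$. Let $\M g[N]$ be the moduli space of curves with symplectic level $N$ structure. Both are smooth irreducible varieties, and we write $t\colon\M g[N]\to\A g[N]$ for the Torelli map.

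Let $E=\CC^g$, with basis $x_1,\dots,x_g$. On $\HH_g$ we identify the fibres of the Hodge bundle $\EE$ with $E$ by $x_j=dz_j$. We identify the cotangent spaces with $\Sym^2E$ by $x_ix_j=d\tau_{ij}$. The Gauss--Manin connection is then given by
\begin{equation}\label{GM}
\nabla x_j=\sum_k x_jx_k\otimes b_k ,
\end{equation}
where the $b_k$ are flat sections.

For a partition $\mu=(\mu_1\ge\dots\ge\mu_g\ge0)$, let $E_\mu$ be the irreducible representation of $\GL(E)$ of highest weight $\mu$ and $\EE_\mu$ the associated bundle. The local system $\VV_\mu$ carries a variation of Hodge structure of weight $|\mu|$ with last Hodge step $F^{|\mu|}=\EE_\mu$. We keep the same names for pullbacks. If $Y$ is a smooth variety with a morphism to $\A g[N]$, we call the elements of
$$
\Hol^p(Y,\mu)=F^{p+|\mu|}H^p(Y,\VV_\mu\otimes\CC)
$$
the \emph{holomorphic classes} of degree $p$. For $Y=\M g[N]$ and $p=3g-3$ this is the version with level of the space studied in \cite[\S13]{CFG}.

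\begin{lemma}\label{forms}
The space $\Hol^p(Y,\mu)$ is, functorially in $Y$, the space of $\nabla$-closed $\EE_\mu$-valued holomorphic $p$-forms on $Y$ with logarithmic poles at infinity. For $Y=\A g[N]$ the condition at infinity is automatic.
\end{lemma}

\begin{proof}
We argue as in \cite[\S13]{CFG}. Choose a compactification with normal crossing boundary $D$. The subcomplex $F^{p+|\mu|}$ of the logarithmic de Rham complex of the canonical extension begins in degree $p$, with the term $\Omega^p(\log D)\otimes\EE_\mu$. Its $p$th hypercohomology is therefore the space of closed sections of this term. The Hodge spectral sequence degenerates at $E_1$ by \cite{Sa}, which gives the first assertion. The second is the Koecher principle.
\end{proof}

For $1\le r\le g$ put
$$
p_r=g+(g-1)+\dots+(g-r+1).
$$
Thus $p_1=g$, $p_2=2g-1$ and $p_3=3g-3$.

\begin{lemma}\label{rows}
If $\mu_r>0$ and $p<p_r$, then $\Hol^p(\A g[N],\mu)=0$.
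\end{lemma}

\begin{proof}
The graded pieces of the Hodge filtration are computed by the dual BGG complex \cite[VI.5]{FC}. Its summands are indexed by the subsets $I\subset\{1,\dots,g\}$. The summand for $I$ lies in degree $\ell(I)=\sum_{i\in I}(g+1-i)$ and has Hodge degree $\ell(I)+\sum_{i\in I}\mu_i$. It can contribute to $H^p$ only if $\ell(I)\le p$. Hence it can contribute to $F^{p+|\mu|}H^p$ only if $I$ contains every $i$ with $\mu_i>0$, and then $p\ge\ell(I)\ge p_r$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Lefschetz Theorem for the Torelli Map}

Let $Z\subset\A g[N]$ be an irreducible subvariety of dimension $d$. We assume that it is \emph{Hodge generic}: its very general point has Mumford--Tate group $\mathrm{GSp}(2g)$. The closure of the Jacobian locus is an example, since its monodromy group is $\Gamma(N)$. Let $q\colon\HH_g\to\A g[N]$ be the projection. Choose a connected submanifold $\Sigma\subset\HH_g$ that $q$ maps isomorphically onto an open subset of the smooth locus of $Z$.

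We need the following case of \cite[Theorem 1.1]{MPT}.

\smallskip\noindent
\emph{Let $W$ be the intersection of $\HH_g$ with an affine subspace of codimension $p$ of the space of symmetric matrices. If an irreducible component $U$ of $W\cap q^{-1}(Z)$ has dimension greater than $d-p$, then $q(U)$ lies in a proper weakly special subvariety of $\A g[N]$.}

\begin{lemma}\label{linear}
Let $p\le d$, and let $s_1,\dots,s_p\in\Sym^2E$ be linearly independent. Then the constant form $s_1\wedge\dots\wedge s_p$ does not vanish identically on $\Sigma$.
\end{lemma}

\begin{proof}
The $s_i$ are the differentials of the components of a surjective linear map $l$ from the symmetric matrices to $\CC^p$. Suppose that $l|_\Sigma$ has rank less than $p$ everywhere. Then each of its fibres has dimension greater than $d-p$ at every point.

Consider the fibre through a point $z\in\Sigma$ with Mumford--Tate group $\mathrm{GSp}(2g)$. By the theorem just quoted, $q(z)$ lies on a proper weakly special subvariety of positive dimension. But a weakly special subvariety through $q(z)$ is the image of an orbit of a connected normal $\QQ$-subgroup of $\Sp(2g)$. It is therefore a point or all of $\A g[N]$, a contradiction.
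\end{proof}

By Kostant \cite{K1}, the $\GL(E)$-module $\wedge^p\Sym^2E$ is a direct sum of pairwise nonisomorphic irreducible modules $F_\nu$. They are indexed by the strict partitions $\nu$ of $p$ with $\nu_1\le g$, and $F_\nu$ has the decomposable highest weight vector
$$
\xi_\nu=\bigwedge_{i\le j<i+\nu_i}x_ix_j .
$$

\begin{proposition}\label{general}
Let $p\le d$, and let $\omega$ be a nonzero holomorphic $p$-form on $\HH_g$ with values in $\EE_\mu$. Then $\gamma^*\omega|_\Sigma\ne0$ for some $\gamma\in\Sp(2g,\QQ)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{linear} there is a point $z\in\Sigma$ at which none of the finitely many $\xi_\nu$ lies in the kernel $K$ of the restriction map
$$
\wedge^p\Sym^2E\longrightarrow\wedge^pT_z^*\Sigma .
$$
Every nonzero submodule of $\wedge^p\Sym^2E$ contains some $F_\nu$. So $K$ contains no nonzero $\GL(E)$-submodule.

Suppose that $\gamma^*\omega|_\Sigma=0$ for all rational $\gamma$. By density the same holds for all $\gamma\in\Sp(2g,\RR)$. After replacing $\omega$ by a real translate we may assume that $\omega_z\ne0$. The stabilizer of $z$ acts on the fibre $\wedge^p\Sym^2E\otimes E_\mu$ through a unitary group that is Zariski dense in $\GL(E)$. Hence the $\GL(E)$-module $S$ generated by $\omega_z$ lies in $K\otimes E_\mu$. The image of the contraction $S\otimes E_\mu^\vee\to\wedge^p\Sym^2E$ is then a nonzero submodule contained in $K$, a contradiction.
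\end{proof}

Let $\gamma\in\Sp(2g,\QQ)$, and choose $M\ge3$ with $\gamma\Gamma(M)\gamma^{-1}\subset\Gamma(N)$. Composing $t$ with $\tau\mapsto\gamma\tau$ gives a morphism
$$
t_\gamma\colon\M g[M]\longrightarrow\A g[N],
$$
whose image is a Hecke translate of the Jacobian locus. The element $\gamma$ identifies $t_\gamma^*\VV_\mu$ with $\VV_\mu$ as a rational variation of Hodge structure.

\begin{theorem}\label{Lefschetz}
Let $g\ge3$, $N\ge3$ and $p\le3g-3$, and let $\mu$ be arbitrary. There are $\gamma_1,\dots,\gamma_k\in\Sp(2g,\QQ)$ and a level $M$ such that
$$
(t_{\gamma_1}^*,\dots,t_{\gamma_k}^*)\colon\Hol^p(\A g[N],\mu)\longrightarrow\Hol^p(\M g[M],\mu)^{\oplus k}
$$
is injective.
\end{theorem}

\begin{proof}
Take for $\Sigma$ a small open set of period matrices of nonhyperelliptic curves. By Lemma~\ref{forms} and Proposition~\ref{general}, the kernels of all the $t_\gamma^*$ have intersection zero. The source has finite dimension, so finitely many $\gamma$ suffice.
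\end{proof}

The range is optimal, because the target is zero for $p>3g-3$. The same proof applies to every Hodge generic subvariety, with its dimension in place of $3g-3$.

Lemma~\ref{linear} also has a consequence in level one. Let $\widetilde Q_\nu$ be the polynomial that expresses the Schubert class of type $\nu$ on the Lagrangian Grassmannian in the Chern classes of the dual tautological bundle. Write $\lambda_i=c_i(\EE)$.

\begin{corollary}
For every strict partition $\nu$ of $3g-3$ with $\nu_1\le g$ we have
$$
\int_{\barM g}\widetilde Q_\nu(\lambda_1,\dots,\lambda_g)>0 .
$$
\end{corollary}

\begin{proof}
Put $p=3g-3$. By \cite{K2}, the invariant form representing the Schubert class is a positive multiple of $i^{p^2}\sum\xi\wedge\bar\xi$, with $\xi$ running over an orthonormal basis of $F_\nu$. Curvature changes sign on passing from the compact dual to $\HH_g$, so the same formula describes the Chern form $\widetilde Q_\nu(\EE)$ of the Hodge metric. Its pullback to $\M g$ is semipositive, and it is nonzero by Lemma~\ref{linear}. Its integral is the intersection number in question, see \cite[\S5]{Ko}.
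\end{proof}

For $\nu=(g,g-1,g-2)$ this is the integral of $\lambda_g\lambda_{g-1}\lambda_{g-2}$ evaluated by Faber and Pandharipande \cite{FP}. That partition governs the rest of the paper.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Theta Series as Differential Forms}\label{theta}

Let $L$ be a positive definite even lattice of rank $2k$, with dual lattice $L^\vee$. Assume that its level divides $N$, that is, $N(w,w)/2\in\ZZ$ for all $w\in L^\vee$. For $v=(v_1,\dots,v_g)\in(L^\vee)^g$ write
$$
q^v=\exp\Big(\pi i\sum_{i,j}(v_i,v_j)\tau_{ij}\Big).
$$
By an \emph{isotropic $r$-frame} we mean a tuple $\eta=(\eta_1,\dots,\eta_r)$ of independent linear forms on $L\otimes\CC$ that span an isotropic subspace for the dual bilinear form. Given $\eta$, put
$$
u_a(v)=\sum_j\eta_a(v_j)\,x_j\in E,\qquad u(v)=(u_1(v),\dots,u_r(v)).
$$
By isotropy, every polynomial in $u(v)$ is pluriharmonic in $v$. The transformation formula for theta series (see \cite{Fr}) therefore says the following.

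\smallskip\noindent
\emph{Let $\rho$ be a representation of $\GL(E)$, and let $P$ be a polynomial map on $E^r$ with $P(Au)=\rho(A)P(u)$. For every $v^0\in(L^\vee)^g$, the series $\sum_{v\in v^0+L^g}P(u(v))\,q^v$ is a Siegel modular form of weight $\rho\otimes\det^k$ on $\Gamma(N)$.}
\smallskip

For a partition $\mu$ with at most $r$ parts and $u\in E^r$, let
$$
e_\mu(u)=\bigotimes_{a=1}^r(u_1\wedge\dots\wedge u_a)^{\otimes(\mu_a-\mu_{a+1})}\in E_\mu .
$$
This map is equivariant, and $e_\mu(u)\ne0$ when the $u_a$ are independent.

For $\nu=(g,g-1,\dots,g-r+1)$, the vector $\xi_\nu$ has weight $(g+1,\dots,g+1,r,\dots,r)$, with $g+1$ occurring $r$ times. So $F_\nu\cong E_\kappa\otimes\det^r$, where $\kappa$ has $r$ parts equal to $g+1-r$. Let
$$
\Omega_r(u)\in\wedge^{p_r}\Sym^2E
$$
be the image of $e_\kappa(u)$, normalized by $\Omega_r(x_1,\dots,x_r)=\xi_\nu$. Then
\begin{equation}\label{equiv}
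\Omega_r(Au)=\det(A)^{-r}A\,\Omega_r(u).
\end{equation}
If the $u_a$ are dependent, $\Omega_r(u)$ is zero. If they are a basis of a subspace $U$, it spans the top exterior power of the $p_r$-dimensional space $U\cdot E\subset\Sym^2E$.

\begin{proposition}\label{alpha}
Suppose that $L$ has rank $2r$, that $\eta$ is an isotropic $r$-frame, and that $\mu$ has at most $r$ parts. Then
$$
\alpha=\sum_{v\in v^0+L^g}q^v\;\Omega_r(u(v))\otimes e_\mu(u(v))
$$
belongs to $\Hol^{p_r}(\A g[N],\mu)$.
\end{proposition}

\begin{proof}
The factor $\det^{-r}$ in \eqref{equiv} cancels the factor $\det^r$ in the transformation formula. Hence $\alpha$ is a $\Gamma(N)$-invariant $p_r$-form with values in $\EE_\mu$. By Lemma~\ref{forms} it remains to show that each term is closed.

Fix $v$, and let $U$ be the span of the $u_a=u_a(v)$. The wedge product of $\Omega_r(u)$ with any element of $U\cdot E$ is zero. By \eqref{GM}, the $1$-forms occurring in $\nabla u_a$ lie in $U\cdot E$, and so do those in $\nabla e_\mu(u)$.

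The $\eta_a$ span a maximal isotropic subspace. So the bilinear form equals $\sum_a(\eta_a\otimes\eta_a'+\eta_a'\otimes\eta_a)$ for suitable linear forms $\eta_a'$, and
$$
d\log q^v=\pi i\sum_{i,j}(v_i,v_j)\,x_ix_j=2\pi i\sum_a u_a\sum_j\eta_a'(v_j)\,x_j
$$
lies in $U\cdot E$ as well.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Expansion at a Totally Degenerate Curve}\label{degenerate}

Glue the tetrahedra with vertices $\{j,j+1,j+2,j+3\}$, for $0\le j\le g-3$, along their common faces. The boundary of this chain is a triangulated sphere with vertices $0,\dots,g$. Its set of edges
$$
\mathcal E=\{(i,j):0\le i<j\le g,\ j-i\le3\}
$$
has $3g-3$ elements. The dual graph is trivalent of genus $g$. The cycles around the vertices $1,\dots,g$ form a basis of its first homology. With suitable orientations, the cycle with coordinates $(w_1,\dots,w_g)$ runs through the edge dual to $e=(i,j)$ with multiplicity
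$$
\ell_e(w)=w_j-w_i,\qquad\text{where } w_0=0 .
$$
We use the same notation when the $w_j$ are vectors, and we regard $\ell_e$ as a linear form on $E$.

Let $C_0$ be the stable curve with rational components that has this dual graph. All its nodes are nonseparating. Its deformation space has coordinates $s=(s_e)_{e\in\mathcal E}$, with $s_e$ smoothing the node $e$. Choose a symplectic basis whose second half lifts the above cycles and whose first half lies in the span of the vanishing cycles. By the Picard--Lefschetz formula and the extension theorem for periods \cite{Na},
$$
\tau(s)=\frac1{2\pi i}\sum_{e\in\mathcal E}\log(s_e)\,\ell_e\otimes\ell_e+h(s),
$$
with $h$ holomorphic at $s=0$. For $u,w\in E$ this gives
\begin{equation}\label{pull}
t^*(uw)=\frac1{2\pi i}\sum_{e}\big(\ell_e(u)\ell_e(w)+s_e\,\beta_e(u,w)\big)\frac{ds_e}{s_e},
\end{equation}
where the $\beta_e$ are bilinear forms depending holomorphically on $s$. It also gives
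\begin{equation}\label{qv}
t^*q^v=\exp\Big(\pi i\sum_{i,j}(v_i,v_j)h_{ij}(s)\Big)\prod_e s_e^{(\ell_e(v),\,\ell_e(v))/2}.
\end{equation}

The leading part of \eqref{pull} is, up to the factor $2\pi i$, the linear map
$$
R\colon\Sym^2E\longrightarrow\CC^{\mathcal E},\qquad uw\longmapsto(\ell_e(u)\ell_e(w))_e .
$$
The next lemma restates the classical infinitesimal rigidity of a chain of tetrahedra.

\begin{lemma}\label{rigid}
Let $P_0=0,P_1,\dots,P_g$ be points of $\CC^3$ such that any four consecutive ones are affinely independent. Let $U\subset E$ be the span of the three vectors $u_a=\sum_jP_{j,a}\,x_j$. Then $\dim U=3$, and $R$ is injective on $U\cdot E$.
\end{lemma}

\begin{proof}
The first assertion holds because $P_1,P_2,P_3$ are linearly independent.

Write an element of $U\cdot E$ as $\sum_au_aw_a$ with $w_a=\sum_jW_{j,a}\,x_j$, and put $W_0=0$. It lies in the kernel of $R$ exactly when
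\begin{equation}\label{flex}
(P_j-P_i)\cdot(W_j-W_i)=0\qquad\text{for all }(i,j)\in\mathcal E ,
\end{equation}
the dot denoting the standard bilinear form. Assume this, and let $B$ be the $3\times3$ matrix with $BP_j=W_j$ for $j=1,2,3$. The six equations with $j\le3$ say that $B$ is skew-symmetric. So replacing each $W_j$ by $W_j-BP_j$ changes neither $\sum_au_aw_a$ nor \eqref{flex}, and we may assume that $W_0=\dots=W_3=0$.

If $W_{j-3}=W_{j-2}=W_{j-1}=0$, then $W_j$ is orthogonal to $P_j-P_{j-1}$, $P_j-P_{j-2}$ and $P_j-P_{j-3}$. These form a basis, so $W_j=0$. By induction all $W_j$ vanish.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Automorphic Classes in the Middle Cohomology}

Write $N_0=N$ if $N$ is odd and $N_0=N/2$ if $N$ is even. The case $r=3$ of the following theorem concerns the middle cohomology of $\M g[N]$.

\begin{theorem}\label{fixedlevel}
Let $g\ge3$ and $r\in\{1,2,3\}$. Let $N\ge5$ be such that $-1$ is not a square modulo $N$. Then
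$$
t^*\colon\Hol^{p_r}(\A g[N],\mu)\longrightarrow\Hol^{p_r}(\M g[N],\mu)
$$
is nonzero if and only if $\mu$ has at most $r$ parts. In that case its rank is at least $N_0^{\,r(g-r)}$.
\end{theorem}

\begin{proof}
If $\mu$ has more than $r$ parts, the source is zero by Lemma~\ref{rows}. Assume that it has at most $r$ parts.

By hypothesis $N=mD$, where $D$ is $4$ or a prime congruent to $3$ modulo $4$. Let $\mathcal O\subset\CC$ be the quadratic ring of discriminant $-D$. On the real vector space $\CC^r$ take
$$
(w,w')=\frac2N\,\mathrm{Re}\sum_aw_a\overline{w_a'},\qquad L=m\sqrt{-D}\;\mathcal O^r .
$$
Then $L$ is even of rank $2r$, its dual is $\mathcal O^r$, and its level divides $N$. The coordinate functions $\eta_a(w)=w_a$ form an isotropic $r$-frame.

Define $P_0=0,P_1,\dots,P_g\in\ZZ^3$ by letting the steps $P_j-P_{j-1}$ run cyclically through the three standard basis vectors. These points satisfy the hypothesis of Lemma~\ref{rigid}, and $P_j-P_i\in\{0,1\}^3$ for all $(i,j)\in\mathcal E$. Let $v_j^0\in\ZZ^r\subset L^\vee$ consist of the first $r$ coordinates of $P_j$, and let $\alpha$ be the class of Proposition~\ref{alpha}.

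Consider the positive definite quadratic form
$$
Q(v)=\frac12\sum_{e\in\mathcal E}(\ell_e(v),\ell_e(v)).
$$
For $v\in v^0+L^g$, each coordinate of $\ell_e(v)$ is congruent modulo $m\sqrt{-D}\,\mathcal O$ to the corresponding coordinate of $\ell_e(v^0)$, which is $0$ or $1$. A nonzero element of this ideal has absolute value at least $\sqrt{mN}>2$. So a coordinate that changes acquires absolute value greater than $1$. It follows that $v^0$ is the unique minimum of $Q$ on $v^0+L^g$.

Now express $t^*\alpha$ in the frame of the $ds_e/s_e$ and the $x_j$. Evaluate its coefficients at the point where all $s_e$ equal a small real number $\epsilon>0$. By \eqref{pull} and \eqref{qv}, the term of $v$ is bounded by $Ce^{CQ(v)}\epsilon^{Q(v)}$, with $C$ independent of $v$ and $\epsilon$. Hence, as $\epsilon\to0$, the value of $\epsilon^{-Q(v^0)}t^*\alpha$ tends to a nonzero multiple of
$$
(\wedge^{p_r}R)\big(\Omega_r(u(v^0))\big)\otimes e_\mu(u(v^0)).
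$$
The vectors $u_a(v^0)$ are the first $r$ of the three vectors in Lemma~\ref{rigid}. So the limit is nonzero, and $t^*\alpha\ne0$.

For the rank, note that $t^*$ is equivariant for $\Sp(2g,\ZZ/N)$. Let $T$ be the integral matrix $(v_i^0\cdot v_j^0)$, formed with the standard product on $\ZZ^r$. The translation by an integral symmetric matrix $B$ multiplies $\alpha$ by $\exp(2\pi i\,\Tr(TB)/N)$. This character determines $T$ modulo $N_0$. It therefore determines the column space of $T$ in $(\ZZ/N_0)^g$, which is a free direct summand of rank $r$ because $v_1^0,\dots,v_r^0$ is a basis of $\ZZ^r$.

The subgroup $\GL(g,\ZZ)\subset\Sp(2g,\ZZ)$ carries this summand to the graph of any homomorphism $(\ZZ/N_0)^r\to(\ZZ/N_0)^{g-r}$. The translates of $t^*\alpha$ thus include nonzero eigenvectors for at least $N_0^{\,r(g-r)}$ distinct characters.
\end{proof}

Freitag and Pommerening \cite{FrP} proved that a holomorphic form of degree less than $g(g+1)/2$ on $\A g[N]$ extends holomorphically to every smooth compactification.

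\begin{corollary}\label{pg}
For $N$ as in Theorem~\ref{fixedlevel}, a smooth projective model of $\M g[N]$ has geometric genus at least $N_0^{\,3g-9}$.
\end{corollary}

\begin{proof}
Take $r=3$ and $\mu=0$. For $g\ge4$ the form $\alpha$ and its translates extend to a smooth compactification of $\A g[N]$ by \cite{FrP}. For $g=3$ they extend because they are given by cusp forms, as $\Omega_3(u(v))$ vanishes when $v_1,v_2,v_3$ are dependent. Their pullbacks are therefore holomorphic on a smooth projective model.
\end{proof}

\begin{remark}\label{necessary}
For $g\ge7$, $r=3$ and $\mu=0$, the condition on $-1$ is necessary. In this range the holomorphic $(3g-3)$-forms are singular modular forms \cite{We}, and they are sums of theta series of positive definite spaces $V$ of dimension $6$ (see \cite{Ho,Fr}). Suppose that $-1$ is a square modulo $N$ and that one of these forms is nonzero and $\Gamma(N)$-invariant. By averaging, for some $V$ and every prime $p$ there is a nonzero Schwartz function on $V_p^g$ fixed by the local group of level $N$.

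Let $\varepsilon_p$ be the local discriminant character of $V$. If $p\equiv1\bmod4$, then $\varepsilon_p(-1)=1$. For the other $p$, the element $\mathrm{diag}(1,\dots,1,-1)$ of $\GL(g,\ZZ_p)$ lies in the local group. As $g>6$, some $\GL(g,\ZZ_p)$-translate of the function is nonzero at a point with $v_g=0$, and again $\varepsilon_p(-1)=1$. Since $\varepsilon_\infty(-1)=-1$, this contradicts the product formula. In particular no such form exists in level one.
\end{remark}

We now relate the Hodge structures that arise to Siegel cusp forms of degree three. Let $g\ge4$. Let $F$ be a nonzero linear combination of series
\begin{equation}\label{F}
\sum_{v\in v^0+L^3}\det\big(\eta_a(v_b)\big)^{g-2}\,q^v
\end{equation}
on $\HH_3$, where the lattices $L$ have rank $6$, the $\eta$ are isotropic $3$-frames and $v^0\in(L^\vee)^3$. Let $N\ge3$ be a common multiple of the levels. Then $F$ is a cusp form of degree $3$, weight $g+1$ and level $N$.

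Let $Y$ be the $(g-3)$-fold fibre power of the universal abelian threefold over $\A3[N]$. It has dimension $3g-3$, and $\omega_F=F\,d\tau\wedge dz$ is a canonical form on it. Let $H_F\subset H^{3g-3}(Y,\QQ)$ be the smallest Hodge substructure whose complexification contains the class of $\omega_F$. This is the class that \cite{FC} attaches to $F$ in $H^6(\A3[N],\VV_{g-3,g-3,g-3})$. We write $H_!$ for the image of compactly supported cohomology in ordinary cohomology.

\begin{theorem}\label{motives}
The Hodge structure $H_F$ is pure of weight $3g-3$. There is a level $M$ such that every simple summand of $H_F$ embeds in $H^{3g-3}_!(\M g[M],\QQ)$.
\end{theorem}

\begin{proof}
Put $n=3g-3$. Extend each $v^0$ in \eqref{F} by $g-3$ zero vectors. Let $\alpha$ be the corresponding linear combination of the forms of Proposition~\ref{alpha}, with $\mu=0$. By \cite{FrP} it extends to a smooth projective toroidal compactification $\overline A$ of $\A g[N]$.

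Decompose $\tau\in\HH_g$ into diagonal blocks $\tau_1$, $\tau_2$ of sizes $3$, $g-3$ and an off-diagonal block $z$. A cone of maximal dimension for the boundary component $\mathrm{Im}\,\tau_2\to\infty$ defines a stratum $j\colon Y\to\overline A$, with coordinates $\tau_1$ and $z/N$. The terms of $\alpha$ with $(v_4,\dots,v_g)\ne0$ contain a monomial that vanishes on this stratum. For the other terms,
$$
\Omega_3(u(v))=\pm\det\big(\eta_a(v_b)\big)^{g-2}\,d\tau_1\wedge dz ,
$$
with a fixed sign. Thus $j^*\alpha$ is a nonzero multiple of $\omega_F$; compare \cite{Ma}.

Let $H\subset H^n(\overline A,\QQ)$ be the smallest Hodge substructure containing the class of $\alpha$. By minimality $j^*H=H_F$, so $H_F$ is pure. Since $H$ is polarizable, minimality also shows that every nonzero substructure of $H$ has a nonzero part of type $(n,0)$.

Choose $\gamma_1,\dots,\gamma_k$ and $M$ as in Theorem~\ref{Lefschetz}. Choose a smooth projective compactification $X$ of $\M g[M]$ to which the $t_{\gamma_i}$ extend, and call its boundary $\partial X$. The kernel of the composition
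$$
H\longrightarrow H^n(X,\QQ)^{\oplus k}\longrightarrow H^n(\M g[M],\QQ)^{\oplus k}
$$
has no part of type $(n,0)$, so it is zero. Moreover $F^nH^n(\partial X)=0$, because $\dim\partial X<n$. Hence $H$ maps to zero in $H^n(\partial X,\QQ)^{\oplus k}$, and its image comes from compactly supported cohomology. So $H$ embeds in $H^n_!(\M g[M],\QQ)^{\oplus k}$. By semisimplicity, $H_F$ is isomorphic to a direct summand of $H$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Constructing Teichm\"uller Cusp Forms of Level One}\label{concomitant}

Let $\delta$ be the boundary divisor of the stack $\barM g$ and $\Delta_0$ its component of irreducible nodal curves. Let $\EE^{(2)}\cong\Omega^1_{\barM g}(\log\delta)$ be the bundle of quadratic differentials. Up to a constant, the codifferential of the Torelli map is the multiplication $\Sym^2\EE\to\EE^{(2)}$. Mumford's isomorphism \cite{Mu} reads $\det\EE^{(2)}\cong\det^{13}(\EE)(-\delta)$.

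Put $\kappa=(g-2,g-2,g-2,0,\dots,0)$. Restrict the $(3g-3)$rd exterior power of the multiplication map to the summand $\EE_\kappa\otimes\det^3(\EE)$ found in \S\ref{theta}. We obtain
$$
\chi\colon\EE_\kappa\longrightarrow{\det}^{10}(\EE)(-\delta),
$$
a Teichm\"uller cusp form of highest weight $(10,\dots,10,12-g,12-g,12-g)$. It is one irreducible component of the vector-valued form that Matone and Volpato \cite{MV} derive from Mumford's isomorphism. We abbreviate $\chi(e_\kappa(u))$ to $\chi(u)$.

At a smooth curve $C$ we have $\chi(u)\ne0$ exactly when the span $U$ of $u_1,u_2,u_3$ satisfies $U\cdot H^0(\omega_C)=H^0(\omega_C^2)$. This condition also occurs in the work of Colombo and Pirola \cite{CP}. For $g=3$ the form $\chi$ has weight $9$ and vanishes on the hyperelliptic locus, so it is a multiple of $\chi_9$.

For $m\ge1$, the map $e_{m\kappa}(u)\mapsto\chi(u)^m$ defines the Cartan power
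$$
\chi^m\colon\EE_{m\kappa}\longrightarrow{\det}^{10m}(\EE)(-m\delta).
$$

\begin{proposition}\label{lift}
Let $L$ be an even unimodular lattice of rank $2k$, let $\eta$ be an isotropic $3$-frame, and let $m\ge1$. Then
$$
\Phi_{L,\eta,m}=\sum_{v\in L^g}\chi(u(v))^m\,q^v
$$
is a Teichm\"uller modular form of weight $10m+k$ on $\barM g$. It vanishes to order at least $m$ along $\delta$ and to order at least $m+1$ along $\Delta_0$.
\end{proposition}

\begin{proof}
The series $\sum_ve_{m\kappa}(u(v))\,q^v$ is a Siegel modular form of level one with values in $\EE_{m\kappa}\otimes\det^k(\EE)$. Its pullback extends to $\barM g$ by \cite[\S14]{CFG}. Applying $\chi^m$ gives a section $\Phi$ of $\det^{10m+k}(\EE)(-m\delta)$.

Near the curve $C_0$ of \S\ref{degenerate}, trivialize this line bundle by means of $x_1\wedge\dots\wedge x_g$ and $\bigwedge_eds_e/s_e$. Then $\Phi$ is a uniformly convergent sum of holomorphic functions of $s$, one for each $v$. If $\ell_e(v)\ne0$, the term of $v$ is divisible by $s_e^{(\ell_e(v),\ell_e(v))/2}$, by \eqref{qv}. If $\ell_e(v)=0$, then $\ell_e$ vanishes on every $u_a(v)$. In that case \eqref{pull} shows that $s_e$ divides $\chi(u(v))$, so the term is divisible by $s_e^m$. In both cases $s_e$ divides the term. The divisor $s_e=0$ is a branch of the irreducible divisor $\Delta_0$, which proves the last assertion.
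\end{proof}

Let $L$ be the Niemeier lattice with root system $A_3^8$. Let $\iota_c\colon L\otimes\RR\to\RR^3$ be the orthogonal projection onto the span of the $c$th component, followed by an isometry. The three coordinates of
$$
\eta=\iota_1+\frac{i}{\sqrt2}\,(\iota_2+\iota_3)
$$
form an isotropic frame.

\begin{theorem}\label{levelone}
For these $L$ and $\eta$ and every $g\ge3$, the form $\Phi_{L,\eta,2}$ is a nonzero Teichm\"uller cusp form of level one and weight $32$. Its order along $\Delta_0$ is exactly $3$.
\end{theorem}

\begin{proof}
We use the trivialization of the previous proof. It suffices to show that the coefficient of $\prod_es_e$ is nonzero. Since $m=2$, that proof shows that $v$ contributes to this coefficient only if every $\ell_e(v)$ is a root. This says that any four consecutive members of $v_0=0,v_1,\dots,v_g$ form a regular tetrahedron whose edges are roots.

Let $a,b$ be roots with $(a,b)=1$. They lie in one component, and in its standard coordinates we may write $a=f_1-f_2$ and $b=f_1-f_3$. The only root of $L$ with inner product $1$ with both is $f_1-f_4$. So a triangle of roots has exactly one completion to such a tetrahedron, and $v_{j+4}=v_j$ for all $j$. The contributing $v$ thus correspond to the triples $(v_1,v_2,v_3)$ of roots with pairwise inner product $1$. There are $12\cdot4=48$ of them in each component, and all have the same Gram matrix.

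Let $u^0$ be the triple of Lemma~\ref{rigid} for the sequence $P_j$ of period $4$ that consists of the origin and the three standard basis vectors. By that lemma, $\chi(u^0)$ is nonzero at $s=0$. For a contributing $v$ we have $u_a(v)=\sum_b\eta_a(v_b)u^0_b$, and therefore
$$
\chi(u(v))=\det\big(\eta_a(v_b)\big)^{g-2}\chi(u^0).
$$
The Gram determinant of $v_1,v_2,v_3$ is $4$. So the square of $\det(\eta_a(v_b))$ is $4$ on the first component, $4(i/\sqrt2)^6=-\frac12$ on the second and third, and $0$ on the others. The exponential factor in \eqref{qv} depends only on the Gram matrix of $v$. The coefficient is thus a nonzero multiple of
$$
48\,\Big(4^{g-2}+2\big(-\tfrac12\big)^{g-2}\Big),
$$
which is nonzero.
\end{proof}

\begin{remark}
With $m=1$ and a coset of a lattice of rank $6$, the series of Proposition~\ref{lift} has weight $13$. It is then the pullback of the form $\alpha$ of Proposition~\ref{alpha}, with $\mu=0$. The smallest weight that the construction reaches in level one is $14$, for $L=E_8$ and $m=1$. These series vanish for odd $g$, as $v\mapsto-v$ shows. We have not decided for which even $g$ they are nonzero.
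\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
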